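\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Nn}{\mathbb N}
\newcommand{\E}{\mathcal E}\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}\newcommand{\im}{\mathrm i}
\newcommand{\ep}{\epsilon}\newcommand{\uno}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Almost global stability and its failure for Hamiltonian semi-linear Klein-Gordon equations on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether, for almost every mass, solutions of Hamiltonian Klein-Gordon equations with data of size $\ep$ in $H^s$ keep that size in $H^s$ up to any time $\ep^{-r}$, provided $s$ is large. We prove that they do on flat tori, compact Lie groups and products of these with Zoll manifolds. We also prove that the statement is false on general compact manifolds: on the product of two spheres and a Heisenberg nilmanifold, the $H^s$ norm can grow from $\ep$ to $1$ in time $\ep^{-r}$, with $r$ independent of $s$.
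\end{abstract}

\section{Introduction}

On a compact Riemannian manifold $(M,g)$ without boundary, of dimension $d$, we study the equation
\begin{equation}\label{KG}
(\partial_t^2-\Delta_g+V+m^2)v=-\partial_2f(x,v).
\end{equation}
Here $m>0$, $V\ge0$ is smooth, and $f\in C^\infty(M\times\R,\R)$ is $O(v^3)$ near $v=0$. We measure a real solution by
\[
\E_s(t)=\|v(t)\|_{H^s}+\|\partial_tv(t)\|_{H^{s-1}}.
\]
Call \eqref{KG} \emph{almost globally stable} if, for every $r$ and all $s\ge s_0(r)$, the bound $\E_s(0)\le\ep\ll1$ implies $\E_s(t)\le C\ep$ for $|t|\le\ep^{-r}$. Bambusi, Delort, Gr\'ebert and Szeftel \cite{BDGS} proved this property for almost every $m$ on Zoll manifolds. Their normal form depends on the gaps between the eigenvalue clusters of such manifolds.

\medskip
Without these gaps the small divisors lose derivatives. On $\mathbb T^d$, Delort \cite{De} obtained stability up to a fixed power of $\ep^{-1}$. Bernier, Faou and Gr\'ebert \cite{BFG} reached every power, but in a norm much weaker than that of the data. The most general result is due to Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}. On every compact manifold, and for almost every $m$, they prove existence for $|t|\le\ep^{-r}$ together with $\E_{s_1}(t)=O(\ep)$, when $s$ is large with respect to $r$ and $s_1$. They leave open whether $\E_s(t)$ even stays bounded.

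Theorems without loss are known on tori and other integrable manifolds for equations with superlinear frequencies \cite{BFM,BFLM}. These do not cover \eqref{KG}, and \cite{BFM} points to the lack of a version of Bourgain's cluster lemma for first order systems. See Feola and Massetti \cite{FM} for a recent account, and for upper bounds on the growth of $\E_s$ on $\mathbb T^d$.

\medskip
We prove two results. First, \eqref{KG} is almost globally stable, for almost every $m$ and any $V$, on a class of manifolds which contains Zoll manifolds, flat tori and compact Lie groups and is closed under products. As far as we know this is new already on $\mathbb T^2$. Second, the natural extension to all compact manifolds is false. This answers the question of \cite{BBGI} negatively and shows that a loss of derivatives in their theorem cannot be avoided.

For the first result we filter the solution in time, in the spirit of the modulated Fourier expansions of Cohen, Hairer and Lubich \cite{CHL}. Low frequencies are controlled by a loop integral, as in Kruskal's theory of adiabatic invariants \cite{Kr}. High frequencies are confined by a cluster lemma whose clusters depend on the low frequencies of the equation. This lemma follows ideas of Nekhoroshev \cite{Ne} and Bourgain \cite{Bo}, and its nondegeneracy condition is akin to the one used by Berti and Bolle \cite{BB} for quasi-periodic waves.

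For the second result we make three low modes behave chaotically. Horseshoes in Birkhoff normal forms of wave equations were built by Giuliani, Guardia, Martin and Pasquali \cite{GGMP}. Here the symbols of the horseshoe serve as a control, which moves a high frequency wave up through the spectrum by resonant pulses of the kind used in quantum control \cite{Ch}.

\medskip
Several questions remain. We do not characterize the manifolds on which stability holds. Our counterexample has dimension 7, and we do not know whether one exists among surfaces. We also say nothing about the optimal $s_0(r)$ or about the exceptional masses.

\section{Statement of main results}

\subsection{Almost global stability}

Set $Q_L=\uno_{[0,L^2]}(-\Delta_g)$.

\begin{definition}\label{def}
We say that $(M,g)$ is \emph{of lattice type} if there are a lattice $\Gamma\subset\R^n$, a subset $\mathcal A$ of a translate of $\Gamma$, and an orthogonal decomposition $L^2(M,\C)=\bigoplus_{a\in\mathcal A}E_a$, with projectors $\Pi_a$, such that:
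\begin{itemize}
\item[i)] $E_a$ is spanned by eigenfunctions of $-\Delta_g$ with eigenvalues $|a|^2+O(1)$, uniformly in $a$;
\item[ii)] there is $A_0$ such that, for all $A$, all $L\ge1$ and all functions $b=Q_Lb$,
\[
\|\Pi_a\,b\,\Pi_{a'}\|_{L^2\to L^2}\le C_AL^{A_0}(1+|a-a'|/L)^{-A}\|b\|_{L^2}.
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{thm1}
Let $(M,g)$ be of lattice type and let $V\ge0$ be smooth. There is a null set $\N\subset(0,+\infty)$ with the following property. For $m\notin\N$ and $r\in\Nn$ there is $s_0$ such that, for every $s\ge s_0$ and every $f$ as above, there are $\ep_0,C>0$ for which any real data with $\E_s(0)\le\ep<\ep_0$ generate a unique solution of \eqref{KG} in $C^0H^s\cap C^1H^{s-1}$ on $[-\ep^{-r},\ep^{-r}]$, and
\[
\E_s(t)\le C\ep\qquad\text{for }|t|\le\ep^{-r}.
\]
\end{theorem}

\noindent{\bf Comments}

The following manifolds are of lattice type. In each case one uses $\|b\|_{L^\infty}\le CL^{d/2}\|b\|_{L^2}$ when $|a-a'|=O(L)$.

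\emph{Flat tori.} Take $E_a=\C e^{\im a\cdot x}$.

\emph{Compact connected Lie groups} with a bi-invariant metric, and their homogeneous spaces with the induced metric. Take the isotypic components, $a$ being the highest weight plus the half sum of the positive roots. Casimir's formula gives i). The highest weights in a tensor product differ from that of one factor by a weight of the other. Hence $\Pi_ab\Pi_{a'}=0$ for $|a-a'|>CL$.

\emph{Zoll manifolds.} The large eigenvalues of $\sqrt{-\Delta_g}$ lie within $O(1/n)$ of an arithmetic progression $(a_n)$ \cite{CV}, which gives i) for the corresponding clusters. By \cite[Proposition 1.2.1]{DS2}, the integral of a product of three normalized functions from the clusters $n,n',n''$ is $O(n''^{A_0+A}|n-n'|^{-A})$ for every $A$, if $|n-n'|\ge2n''$. This gives ii). Thus theorem \ref{thm1} contains the main theorem of \cite{BDGS}.

\emph{Products} of manifolds of lattice type. Expand $b$ into $O(L^d)$ products of eigenfunctions.

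By lifting solutions, the theorem also holds on finite Riemannian quotients of all these manifolds, for instance on every compact flat manifold.

\subsection{Instability}

Let $X$ be the Heisenberg nilmanifold, that is, the quotient of $\R^3$ by the group generated by the maps sending $y$ to
\[
(y_1+2\pi,y_2,y_3),\qquad(y_1,y_2+2\pi,y_3+y_1),\qquad(y_1,y_2,y_3+2\pi).
\]
Its Laplacian is $\Delta_X=(\partial_1+\frac{y_2}{2\pi}\partial_3)^2+\partial_2^2+\partial_3^2$. Let $S_1,S_2$ be two copies of the unit sphere of $\R^3$. We give $M=S_1\times S_2\times X$ the product metric for which
\begin{equation}\label{M}
\Delta_g=\Delta_{S_1}+\sqrt2\,\Delta_{S_2}+\pi\sqrt3\,\Delta_X.
\end{equation}

\begin{theorem}\label{thm2}
Let $M$ be this manifold, $V=0$ and $\varkappa\ge0$. There is $r\in\Nn$ such that, for almost every $m>0$, there are a real analytic $f=O(v^4)$, polynomial in $v$, and a number $s_0$ with the following property. For every $s\ge s_0$ and every small enough $\ep$, there are smooth real data with $\E_s(0)\le\ep$ whose solution satisfies
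\[
\E_{s-\varkappa}(t)>1\qquad\text{for some }t\in[0,\ep^{-r}].
\]
\end{theorem}

\noindent{\bf Comments}

Since $r$ does not depend on $s$, no choice of $s_0(r)$ restores stability, even if a fixed loss of derivatives is allowed. By \cite{BBGI}, for large $s$ these solutions exist on the whole interval and their low norms remain $O(\ep)$. If $X$ is replaced by a flat torus, theorem \ref{thm1} applies instead.

\section{Proof of the main results}

Let $\lambda_j$ be the eigenvalues of $-\Delta_g+V$. Set $\omega_j=\sqrt{\lambda_j+m^2}$ and $\Lambda=\sqrt{-\Delta_g+V+m^2}$. We denote by $\Omega_k(L)$ the set of sums of at most $k$ terms $\pm\omega_j$ with $\lambda_j\le L^2$. By Weyl's law it has $O(L^{dk})$ elements. We write $f'(v),f''(v)$ for the derivatives in the second variable.

\subsection{Small divisors}

Part i) of the next lemma holds on any compact manifold. It is essentially due to Delort and Szeftel \cite{DS1}, see also \cite{BBGI}.

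\begin{lemma}\label{div}
There is a null set $\N$ such that, for all $k,b\in\Nn$, there is $C$ for which the following holds when $m\notin\N$ and $L\ge L_0(m,k,b)$.
\begin{itemize}
\item[i)] Let $\sum_ie_i\omega_{j_i}$, $e_i=\pm1$, be one of the sums defining $\Omega_k(L)$. Assume that a real number $c$, at distance at least $L^{-b}$ from all the $\lambda_{j_i}$, satisfies $\sum_{\lambda_{j_i}>c}e_i\ne0$. Then $|\sum_ie_i\omega_{j_i}|\ge L^{-C}$.
\item[ii)] Let $\gamma_1,\dots,\gamma_j\in\Gamma$ be linearly independent, of length at most $L^3$, and let $\nu_1,\dots,\nu_j\in\Omega_k(L)$. The vector $p$ in the span of the $\gamma_i$ such that $p\cdot\gamma_i=\nu_i$ for all $i$ satisfies $\big|1-|p|^2\big|\ge L^{-C}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu=m^2$ range over a compact interval of $(0,+\infty)$. Each part concerns $O(L^C)$ functions of $\mu$. It suffices to show that each of them has modulus less than $\delta$ only on a set of measure $O(L^C\delta^{1/C})$. The Borel--Cantelli lemma along dyadic $L$ then concludes.

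i) Let $F(\mu)$ be the sum and $x_i=(\lambda_{j_i}+\mu)^{-1}$. For $l\ge1$, $F^{(l)}$ is a nonzero constant times $\sum e_ix_i^{l-1/2}$. There is a function, with derivatives of order at most $k$ bounded by $L^C$, which equals $x_i^{-1/2}$ at $x_i$ if $\lambda_{j_i}>c$ and vanishes at the other $x_i$. By Newton's formula, the polynomial $P$ of degree less than $k$ interpolating it at the $x_i$ has coefficients $O(L^C)$. Since $\sum e_ix_i^{1/2}P(x_i)$ is a nonzero integer, $\max_{1\le l\le k}|F^{(l)}(\mu)|\ge L^{-C}$.

The derivatives of $F$ are bounded. We may therefore cut the interval into $O(L^C)$ pieces, on each of which a fixed derivative has modulus at least $L^{-C}/2$. On such a piece $\{|F|<\delta\}$ has measure $O(L^C\delta^{1/k})$.

ii) We have $|p|^2=\langle K^{-1}\nu,\nu\rangle$, where the Gram matrix $K$ has eigenvalues in $[L^{-C},L^C]$. Let $G(\mu)$ be the product of the numbers $1-|p|^2$ over all choices of the signs of all the terms in $\nu_1,\dots,\nu_j$. It is even in each term, so it is a polynomial in $\mu$ of bounded degree.

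For large $\mu$ and each choice of signs, $\nu=\sqrt\mu\,\mathbf n+O(L^2/\sqrt\mu)$ with $\mathbf n\in\Z^j$. At $\mu=L^{C'}$, with $C'$ large, we thus have $|p|^2\ge2$ if $\mathbf n\ne0$ and $|p|^2\le1/2$ if $\mathbf n=0$. Hence $G$ has a coefficient of modulus at least $L^{-C}$, and $\{|G|<\delta\}$ has measure $O(L^C\delta^{1/C})$. On our compact interval every factor of $G$ is $O(L^C)$, so the same estimate holds for each factor.
\end{proof}

\begin{lemma}\label{chain}
Let $M$ be of lattice type, $m\notin\N$ and $k\in\Nn$. There is $C_1=C_1(k)$ such that, for large $L$ and all $N\ge L^{C_1+7}$, one can find $S\subset\mathcal A$ with
\[
\mathcal A\cap\{N\le|a|\le2N\}\subset S\subset\{N/2\le|a|\le4N\}
\]
and such that $a\in S$, $a'\in\mathcal A\setminus S$, $|a-a'|\le L^3$ imply
\[
\dist\big(|a|-|a'|,\Omega_{2k}(L)\big)>L^{-C_1}.
\]
\end{lemma}

\begin{proof}
Call $a,a'$ linked if $|a-a'|\le L^3$ and the above distance is at most $L^{-C_1}$. Consider chains of successively linked points in the shell $N/4\le|a|\le8N$. A step $\gamma$ from $a$ satisfies $\gamma\cdot a/|a|=\nu+O(L^{-C_1})$ for some $\nu\in\Omega_{2k}(L)$. Put $\delta_j=L^{jC_2-C_1}$. Below, the exponents $C$ do not depend on $C_1,C_2$. We choose $C_2$ large with respect to them, and then $C_1$ much larger.

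We claim that a chain whose steps span a space $W$ of dimension $j$ has diameter less than $\delta_jN$. This is clear for $j=0$. Assume it in lower dimensions, and take a chain contradicting it. Each point $a$ of the chain lies in a subchain whose diameter is between $\delta_{j-1}N$ and $2\delta_{j-1}N$. By induction the steps of this subchain span $W$. So $W$ has a basis of steps $\gamma_i$ with $\gamma_i\cdot a/|a|=\nu_i+O(L^3\delta_{j-1})$.

Consequently the orthogonal projection $p(a)$ of $a/|a|$ on $W$ is within $L^C\delta_{j-1}$ of one of the $O(L^C)$ vectors of lemma \ref{div} ii). As $|p(a)|\le1$, this gives $1-|p(a)|^2\ge L^{-C}$. Moreover $p(a)$ changes by $O(\delta_{j-1})$ at each step. Its values along the whole chain therefore form a set of diameter $O(L^C\delta_{j-1})$.

The component $a^\perp$ of $a$ orthogonal to $W$ is constant along the chain, and
\[
a=a^\perp+|a^\perp|\,\frac{p(a)}{\sqrt{1-|p(a)|^2}}.
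\]
So the chain has diameter $O(L^C\delta_{j-1}N)<\delta_jN$, a contradiction. This proves the claim.

Since $\delta_n<1/2$, the set $S$ of points joined by a chain to $\{N\le|a|\le2N\}$ has the required properties.
\end{proof}

\subsection{Time-frequency expansions}\label{tf}

Fix an integer $\sigma>d/2$. In this subsection and the next, $v$ is a solution with $\E_s(0)\le\ep$ and $\E_s\le C_*\ep$ on $[0,T]$, where $T\le\ep^{-r}$. Constants in $O(\cdot)$ may depend on $m,s,f,C_*$.

By local existence theory $v$ extends, with $\E_s=O(\ep)$, for a time $2\ep^{-1/2}$ on both sides. We multiply it by a cutoff in time and keep the name $v$. With $D_t=-\im\partial_t$ we then have, on $\R$,
\[
(D_t^2-\Lambda^2)v=f'(v)+\rho,
\]
where $\rho$ is $O(\ep)$ in $H^{s-1}$ and vanishes within distance $\ep^{-1/2}$ of $[0,T]$.

The notation $O(\delta)$ refers to bounds uniform in $t\in\R$, while $O_*(\delta)$ means $O\big(\delta(1+\ep^{1/4}\dist(t,[0,T]))^B\big)$. Thus $\rho=O_*(\ep^{B/4})$. We fix $B$ so large, depending on $r$ and $s$, that $\rho$ is smaller than all the other errors below.

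Let $\varphi\in C_0^\infty(-1,1)$ be even and equal to 1 near 0. For $\ep^{1/4}\le\eta\le1$ set $\psi(\tau)=(1-\varphi(\tau/\eta))/\tau$ and
\[
F^\pm=\frac{\Lambda\pm D_t}{2\Lambda}\,\varphi\Big(\frac{D_t\mp\Lambda}\eta\Big),\qquad
G=\frac{\psi(D_t-\Lambda)-\psi(D_t+\Lambda)}{2\Lambda}.
\]
With $F=F^++F^-$ and $u^\pm=(2\Lambda)^{-1}(\Lambda\pm D_t)v$, one has
\begin{equation}\label{FG}
\begin{gathered}
F+G(D_t^2-\Lambda^2)=1,\\
u^\pm-F^\pm v=\pm(2\Lambda)^{-1}\psi(D_t\mp\Lambda)(D_t^2-\Lambda^2)v.
\end{gathered}
\end{equation}
The operators $\varphi((D_t\mp\Lambda)/\eta)$ and $\psi(D_t\mp\Lambda)$ are convolutions in time with $e^{\pm\im t\Lambda}$ times a rapidly decreasing function of $\eta t$. Hence $F^\pm$ has norm $O(1)$ and $\Lambda G$ has norm $O(1/\eta)$, for both kinds of bounds and in any Sobolev space.

Let $k\in\Nn$, $L=\ep^{-4k/s}$ and $\Pi=\uno_{[0,L^2]}(-\Delta_g+V)$. Put $z^\pm=\Pi F^\pm v$ and $z=z^++z^-$. Denote by $\V(z)$ the sum of the terms of degree at most $2k$ in the formal power series solving $\V=z+\Pi Gf'(\V)$. The term of degree $l$ comes from an $l$-linear map of norm $O(\eta^{1-l})$ on $L^\infty(\R,H^\sigma)$. So it is $O(\ep^{3l/4})$, and its time spectrum lies in $\Omega_l(L)+[-l\eta,l\eta]$.

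\begin{lemma}\label{exp}
If $s\ge2\sigma$, then $v=\V(z)+O_*(\ep^k)$ in $H^\sigma$.
\end{lemma}

\begin{proof}
We have $v-\Pi v=O(L^{\sigma-s})=O(\ep^{2k})$. By \eqref{FG}, $v=z+\Pi Gf'(v)+O_*(\ep^k)$. By construction $\V(z)$ satisfies the same equation. We subtract the two, and note that $Gf'$ has Lipschitz constant $O(\ep/\eta)=o(1)$ on functions of size $O(\ep)$.
\end{proof}

\begin{proposition}\label{low}
Let $b\in\Nn$ and $m\notin\N$. If $s$ is large with respect to $r$ and $b$, then on $[0,T]$
\[
\big\|\uno_{[0,\ep^{-2b/s}]}(-\Delta_g+V)\,u^+\big\|_{H^s}\le C_0\ep+o(\ep),
\]
with $C_0$ independent of $C_*$.
\end{proposition}

\begin{proof}
Take $k=r+2b+4$ and $\eta=\ep^{1/4}$. For large $s$, each of the finitely many powers of $L$ that we shall meet is less than $\ep^{-1/8}$. Let $N\le\ep^{-b/s}$ be dyadic. If $N\ge2$, choose by Weyl's law $c\in[N^2/4,N^2]$ at distance at least $L^{-d-1}$ from the $\lambda_j$. If $N=1$, take $c=-1$. Let $P_N=\uno_{(c,L^2]}(-\Delta_g+V)$, and define real functions
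\[
z_\alpha=z+(e^{\im\alpha}-1)P_Nz^++(e^{-\im\alpha}-1)P_Nz^-,\qquad v_\alpha=\V(z_\alpha).
\]

We first show that every $v_\alpha$ is an approximate solution. Let $[\cdot]$ denote truncation at degree $2k$, and set $\mathcal R(z)=(D_t^2-\Lambda^2)z-\Pi F[f'(\V(z))]$. By \eqref{FG},
\[
(D_t^2-\Lambda^2)v_\alpha-\Pi f'(v_\alpha)=\mathcal R(z_\alpha)+O(\ep^k).
\]
Lemma \ref{exp} and the equation for $v$ give $\mathcal R(z)=O_*(\ep^k)$.

Write $\mathcal R(z_\alpha)=\sum_le^{\im l\alpha}\mathcal R_l$. The time spectrum of $\mathcal R_l$ is within $2k\eta$ of the sums $\sum e_i\omega_{j_i}\in\Omega_{2k}(L)$ for which $\sum_{\lambda_{j_i}>c}e_i=l$. By lemma \ref{div} i), these spectra are at mutual distance at least $\ep^{1/8}/2$. Hence $\mathcal R_l=\chi_l(D_t)\mathcal R(z)$, with $\chi_l$ supported in $|\tau|=O(L)$ and $\chi_l^{(j)}=O(\eta^{-j})$. It follows that $\mathcal R_l=O_*(\ep^kL/\eta)=O_*(\ep^{k-1})$.

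Now consider
\[
I(t)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_M\partial_tv_\alpha\,\partial_\alpha v_\alpha\,dx\,d\alpha.
\]
Its derivative is, up to $O_*(\ep^{k-1})$, the mean of $\partial_\alpha\int(\frac12|\partial_tv_\alpha|^2-\frac12|\Lambda v_\alpha|^2-f(v_\alpha))\,dx$, which is zero. So $I(t)-I(0)=O(\ep^{k-1-r})=O(\ep^3N^{-2s})$ on $[0,T]$.

Only the terms of $v_\alpha$ with a factor $P_Nz^\pm$ contribute to $I$. Those of degree at least two are $O(\ep^{7/4}N^{\sigma-s})$, and a time derivative costs $O(L)$. Moreover $(D_t-\Lambda)P_Nz^+=O(\eta\ep N^{-s})$ in $L^2$. Finally, by \eqref{FG}, $P_N(u^+-z^+)=O_*(\ep^{7/4})$ in $H^{s+1}$. Thus, on $[0,T]$,
\[
I=2\|\Lambda^{1/2}P_Nu^+\|_{L^2}^2+O(\ep^{9/4}N^{-2s}).
\]
We multiply by $N^{2s-1}$ and sum over dyadic $N$.
\end{proof}

\subsection{Proof of theorem \ref{thm1}}

We now take $k=r+2$ and $L=\ep^{-4k/s}$. With $C_1$ given by lemma \ref{chain}, set $\eta=L^{-C_1-1}$ and $N_1=L^{C_1+7}$. For large $s$ we have $\eta\ge\ep^{1/4}$. Expanding $f''(\V(z))$ and using lemma \ref{exp}, we get in $H^\sigma$
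\begin{equation}\label{gl}
f''(v)=\sum_{l=1}^{2k}g_l+O_*(\ep^k),
\end{equation}
where $g_l=O(\ep^{l/2})$ is real, with time spectrum in $\Omega_l(L)+[-l\eta,l\eta]$.

Let $\Lambda_0$ be equal to $\max(1,|a|)$ on $E_a$. From now on $F^\pm$ and $G$ are defined with $\Lambda_0$ in place of $\Lambda$, and $u_0^\pm=(2\Lambda_0)^{-1}(\Lambda_0\pm D_t)v$.

\begin{proposition}\label{high}
Let $N_1\le N\le\ep^{-r-1}$, let $S$ be given by lemma \ref{chain}, and set $\Pi_S=\sum_{a\in S}\Pi_a$. Then $\|\Lambda_0^{1/2}\Pi_Su_0^\pm\|_{L^2}^2$ varies by $O(L^{-1}\ep^2N^{1-2s})$ on $[0,T]$.
\end{proposition}

\begin{proof}
We treat the sign $+$; the other is identical. Unless stated otherwise, estimates are in $L^2(M)$.

\emph{Step 1: a linear equation.} Let $P$ and $P'$ be the projectors on $N/8\le|a|\le16N$ and on $N/4\le|a|\le8N$, and let $w=Pv=O(\ep N^{-s})$. Write $v=v_1+v_2$ with $v_1=Q_{N^{3/4}}v$, and put $h=f''(v_1)$. For $s\ge3\sigma$,
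\[
f'(v)=f'(v_1)+hv_2+O(N^{-5s/4}).
\]
Moser's estimate gives $\|f'(v_1)\|_{H^{2s}}=O(N^{3s/4})$, so $P'f'(v_1)=O(N^{-5s/4})$. It also gives $h-Q_{N^{7/8}}h=O(N^{-\infty})$ in $L^\infty$. By definition \ref{def} ii) and Schur's test, $P'h(1-P)=O(N^{-\infty})$, and the same holds for $V$. Finally $Pv_2=w$, and $h-Q_Lf''(v)=O(\ep^k)$ in $L^\infty$.

For a function $b$, set $b^\flat=\sum_{|a-a'|\le L^2}\Pi_a(Q_Lb)\Pi_{a'}$. This operator differs from multiplication by $Q_Lb$ by $O(L^{-\infty})\|b\|_{L^2}$. Define
\[
q_0=P(-\Delta_g-\Lambda_0^2+m^2+V^\flat)P,\qquad q_l=Pg_l^\flat P,\qquad q=\sum_{l=0}^{2k}q_l.
\]
These operators are self-adjoint, and $q_l=O(\ep^{l/2})$. Since $N^{-s/4}\le\ep^k$, the preceding estimates and \eqref{gl} give
\[
(D_t^2-\Lambda_0^2-q)w=\rho_1+\rho_2,
\]
with $\rho_1=O_*(\ep^kN^{-s})$, $\rho_2=O(\ep N^{-s})$ and $P'\rho_2=0$.

\emph{Step 2: splitting the solution.} Put $F_1=\Pi_SF^+$, $F_2=F-F_1$, $z_1=F_1w$ and $z_2=F_2w+G\rho_2$. On the range of $P$ we have $G=O(1/\eta N)=O(1/L)$. Let $J=\lceil s\rceil$. Iterating $w=Fw+G(qw+\rho_1+\rho_2)$, we obtain
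\[
w=w_1+w_2+O_*(\ep^kN^{-s}),\qquad w_i=\sum_{j\le J}(Gq)^jz_i.
\]
We claim that $F_1qw_2$ and $F_2qw_1$ are $O(\ep^kN^{-s})$. Expand each factor $q$ as $\sum q_l$. Products in which the indices $l$ add up to more than $2k$ have the stated size.

All the other products vanish. Indeed, such a product moves the index $a$ by at most $(J+1)L^2\le L^3$, so it cannot connect $\rho_2$ to $S$. It shifts the time frequency by an element of $\Omega_{2k}(L)+[-2k\eta,2k\eta]$. This shift is $O(L)$, so it cannot connect $F^-$ to $F^+$. By lemma \ref{chain}, it cannot connect $\Pi_SF^+$ to $(1-\Pi_S)F^+$ either, since $(2k+2)\eta\le L^{-C_1}$. The claim follows.

We have $(D_t^2-\Lambda_0^2)z_1=F_1(qw+\rho_1)$ and $(D_t^2-\Lambda_0^2)G=1-F$. Therefore
\[
(D_t^2-\Lambda_0^2-q)w_1=F_1qw_2-F_2qw_1+O_*(\ep^kN^{-s})=O_*(\ep^kN^{-s}).
\]

\emph{Step 3: conservation of charge.} As $\Lambda_0^2+q$ is self-adjoint, $\Re\langle D_tw_1,w_1\rangle$ varies by $O(T\ep^{k+1}N^{-2s})=O(\ep^3N^{-2s})$ on $[0,T]$. The time spectrum of $w_1$ lies in $|\tau|=O(N)$. The functions $w_1-z_1$, $N^{-1}(D_t-\Lambda_0)z_1$ and, by \eqref{FG}, $z_1-\Pi_Su_0^+$ are all $O_*(L^{-1}\ep N^{-s})$. So on $[0,T]$
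\[
\Re\langle D_tw_1,w_1\rangle=\|\Lambda_0^{1/2}\Pi_Su_0^+\|^2+O(L^{-1}\ep^2N^{1-2s}).\qedhere
\]
\end{proof}

To prove the theorem we split the modes $a$ into three ranges.

For $N_1\le|a|\le\ep^{-r-1}$, apply proposition \ref{high} with $N=2^jN_1$, multiply by $N^{2s-1}$ and sum. There are $O(|\log\ep|)$ terms, so the total error is $o(\ep^2)$.

For $|a|>\ep^{-r-1}$, note that $(D_t\mp\Lambda_0)u_0^\pm$ is $O(\ep)$ in $H^{s+1}$ on $[0,T]$. By Duhamel's formula, the $H^s$ norm of this part of $u_0^\pm$ varies by $O(T\ep^{r+2})=O(\ep^2)$.

For $|a|<N_1$, apply proposition \ref{low} with an integer $b\ge8k(C_1+7)$. It controls the eigenvalues $\lambda_j\le N_1^4$. The larger eigenvalues contribute $O(N_1^{1-s}\ep)$ to this range.

Altogether $\E_s\le C_0\ep+o(\ep)$ on $[0,T]$, with $C_0$ independent of $C_*$, provided $s$ is large with respect to $r$. Taking $C_*>2C_0$, a continuity argument extends the solution up to $T=\ep^{-r}$. Negative times follow by time reversal. \qed

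\subsection{A chaotic normal form}

From now on $M$ is given by \eqref{M}, $V=0$ and $m\notin\N$. Points of $M$ are written $(x,x',y)$. The first nonzero eigenvalue of $-\Delta_X$ is 1. So the eigenspace $E$ of $-\Delta_g$ for the eigenvalue $2\sqrt2$ consists of the linear functions of $x'$. We identify it with $\C^3$, and denote its frequency by $\nu=(2\sqrt2+m^2)^{1/2}$.

Fix an integer $k\ge2\nu$. Let $K$ be a large odd integer; both $K$ and $r$ will be chosen in terms of $\varkappa$ only. We take
\begin{equation}\label{f}
f=x_3^{4K}\beta(x')\,v^4+x_3'\sin(ky_2)\,v^K.
\end{equation}
Here $\beta$ is the quartic form such that, for $U\in\R^3$,
\[
\int_{S_2}\beta(x')(U\cdot x')^4dx'=2(U_1^2+U_2^2)^2+6(U_1^2+U_2^2)U_3^2+\mu(U_1^2-U_2^2)U_3^2,
\]
with $\mu$ given by lemma \ref{homo}. Such a $\beta$ exists because the left hand side defines an injective linear map on quartic forms, and it is even in $x_3'$. The equation is invariant under the rotations of $S_1$ about the $x_3$ axis. It is also invariant under the isometry $\iota$ which changes the signs of $x_3',y_1,y_2$. This isometry acts on $E$ by $z_3\mapsto-z_3$.

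The functions on $X$ proportional to $e^{\im y_3}$ are the sums $e^{\im y_3}\sum_je^{\im jy_1}h(y_2+2\pi j)$ with $h\in L^2(\R)$. On $h$, the operator $-\Delta_X$ acts as $-\partial_y^2+y^2/4\pi^2+1$, with Hermite eigenfunctions $h_n$. Multiplication by $\sin(ky_2)$ acts as multiplication by $\sin(ky)$.

Let $\ep_0$ be small and $N=\lfloor\ep_0^{-3}\rfloor$. The number $\ep\in[\ep_0,2\ep_0]$ will be chosen in lemma \ref{gen}. Let $\mathcal S$ be the space of functions on $M$ which are proportional to $e^{\im y_3}$ and have angular momentum $N$ about the $x_3$ axis. The eigenvalues of $-\Delta_g$ on $\mathcal S$ are
\begin{equation}\label{spec}
j_1(j_1+1)+\sqrt2\,j_2(j_2+1)+\sqrt3\,n+\text{const},\qquad j_1\ge N,\quad j_2,n\ge0.
\end{equation}
Those with $j_1=N$ and $j_2=0$ are simple in $\mathcal S$. We denote their normalized eigenfunctions by $\phi_n$.

We use the variable $u=(\Lambda^{1/2}v+\im\Lambda^{-1/2}\partial_tv)/\sqrt2$, and consider the data
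\begin{equation}\label{data}
u(0)=\Psi(z_0)+\ep N^{1/2-s}\phi_{N^2},\qquad z_0\in E,\quad|z_0|=\ep,
\end{equation}
with $\Psi$ defined in the next lemma. They satisfy $\E_s(0)=O(\ep)$. After rescaling $\ep_0$ and increasing $r$ by one, it is enough to show that the following assumption is contradictory:
\begin{equation}\label{H}
\text{all the solutions with data \eqref{data} satisfy }\E_{s-\varkappa}\le1\text{ on }[0,\ep^{-r}].
\end{equation}

\begin{lemma}\label{nf}
Let $R=2r+K+3$ and let $s$ be large. There are a real polynomial $Z$ on $E$, and polynomial maps $\Psi,v^\flat$ from $E$ to a finite dimensional space of smooth rotation invariant functions, with the following properties.
\begin{itemize}
\item[i)] They do not depend on $\ep$, and $\Psi(z)=z+O(|z|^3)$.
\item[ii)] $Z$ is invariant under $\iota$ and under $z\mapsto e^{\im\vartheta}z$. Its lowest order part is a positive multiple of the mean over $\vartheta$ of $\int\beta\,(\Re(e^{\im\vartheta}z)\cdot x')^4dx'$.
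\item[iii)] $v^\flat$ is odd, of degree at most $K-2$, and commutes with $\iota$. Its values are polynomials in $(x,x')$, and its linear part is a positive multiple of $\Re z\cdot x'$.
\item[iv)] Under \eqref{H} there is a $C^1$ curve $z(t)=O(\ep)$, depending continuously on $z_0$, such that $z(0)=z_0+O(\ep^R)$ and, on $[0,\ep^{-r}]$,
\[
\im\dot z=\nu z+\partial_{\bar z}Z(z)+O(\ep^R),\qquad\|v-v^\flat(z)\|_{L^\infty}=O(\ep^{K-1}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $R'=2R+r+4$ and $L=\ep^{-\delta}$, and restrict the Hamiltonian to the range of $Q_L$. Apply the finite dimensional Birkhoff algorithm, by Lie transforms, up to degree $R'$. We remove exactly the monomials which fail to commute with $\|u\|_{L^2}^2$ or with $\|u_E\|_{L^2}^2$, where $u_E$ is the projection on $E$. Lemma \ref{div} i), with $c=-1$ or $c$ on either side of $2\sqrt2$, bounds their divisors from below by $L^{-C}$. The dimension and all the coefficients are then $O(L^C)$, which is $O(\ep^{-1/2})$ for small $\delta$.

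We obtain a symplectic map $\Phi$, close to the identity on balls of radius $O(\ep)$. It transforms the Hamiltonian into the sum of the quadratic part, a normal form, and a remainder whose gradient is $O(\ep^{R'-1})$. Let $Z$ be the restriction of the normal form to $E$, and let $\Psi$ be the Taylor polynomial of degree $R'$ of $\Phi|_E$. Let $v^\flat$ be the $v$ component of the terms of $\Psi$ of degree at most $K-2$.

The function $f$ is a polynomial in $v,x,x',e^{\pm\im y_2}$, and the spectral projectors preserve polynomials of given degree in $x,x',e^{\pm\im y_2}$. So the computation of $Z$ and $\Psi$ involves only a fixed finite set of eigenspaces, and does not depend on $L$. The algorithm commutes with the symmetries of the equation. The second term of \eqref{f} affects $\Psi$ only from degree $K-1$ on. This proves i)--iii).

Under \eqref{H}, $Q_Lu$ solves the restricted system up to $O(L^{\varkappa-s+1})$, which is $O(\ep^{R'})$ for large $s$. Put $\tilde u=\Phi^{-1}(Q_Lu)$. As $Q_L\phi_{N^2}=0$, we have $\tilde u(0)=z_0+O(\ep^{R'})$. The quantities $\|\tilde u_E\|^2$ and $\|\tilde u-\tilde u_E\|^2$ vary by $O(\ep^{R'-1-r})$. Hence $\tilde u=O(\ep)$ and $\tilde u-\tilde u_E=O(\ep^{R+1})$ on $[0,\ep^{-r}]$. Now iv) holds with $z=\tilde u_E$.
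\end{proof}

Write $z(t)=\ep e^{-\im\nu t}\zeta(\ep^2t)$. Up to an error $O(\ep^{R-3})$, $\zeta$ follows the flow of $Z^\ep(\zeta)=\ep^{-4}Z(\ep\zeta)$, which is a polynomial in $\ep^2$. Put $\zeta_\pm=(\zeta_1\mp\im\zeta_2)/\sqrt2$. On the hypersurface $\Sigma=\{\zeta_+\bar\zeta_->0\}$ we use the coordinates $\theta=-\arg\zeta_+$, $\xi=e^{\im\theta}\zeta_3$, $|\zeta|$ and $Z^\ep$.

\begin{lemma}\label{homo}
One can choose $\mu$ and an energy level so that, for small $\ep\ge0$ and $|\zeta|=1$, the return map to $\Sigma$ is defined for $\xi$ in a symmetric open set containing $0$ and reads
\[
(\theta,\xi)\mapsto(\theta+\alpha(\xi),\mathcal F(\xi)).
\]
The map $\mathcal F$ is odd, while $\alpha$ and the return time are even. The origin is a hyperbolic fixed point of $\mathcal F$, with a transversal homoclinic orbit $(\xi_j)_{j\in\Z}$. The value $\alpha_*$ of $\alpha(0)$ at $\ep=0$ is an irrational multiple of $\pi$.
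\end{lemma}

\begin{proof}
Let $J=|\zeta_3|^2$, $\Theta=|\zeta_+|^2-|\zeta_-|^2$, $\psi=\arg(\zeta_+\bar\zeta_-)$ and $\varphi=\arg(\zeta_3^2\bar\zeta_+\bar\zeta_-)$. Computing the mean in lemma \ref{nf} ii), we find, up to a positive factor,
\[
Z^0=12|\zeta|^4-4\Theta^2+12J\Big(\sqrt{(|\zeta|^2-J)^2-\Theta^2}\,\cos\varphi-J\Big)+\mu\Re(e^{\im\psi}b).
\]
Here $b=O(J)$ does not depend on $\psi$. It equals $2J(1-J)(2+\cos\varphi)$ when $\Theta=0$ and $|\zeta|=1$.

For $\mu=0$, $\Theta$ is conserved. If $\Theta$ is small, $J=0$ is a saddle of the reduced system in one degree of freedom. It has the homoclinic loop
\[
\sqrt{(1-J)^2-\Theta^2}\,\cos\varphi=J,\qquad|\varphi|<\pi/2.
\]
Along this loop
\[
\dot\psi=2\Theta\Big(8+\frac{12J\cos\varphi}{\sqrt{(1-J)^2-\Theta^2}}\Big),
\]
so the return map is defined near it when $\Theta>0$.

The Melnikov potential is the integral of $\Re(e^{\im\psi}b)$ along the loop. As a function of the initial phase $\psi_0$, it has the form $\Re(e^{\im\psi_0}b_\Theta)$. By dominated convergence, $b_\Theta\to\int2J(1-J)(2+\cos\varphi)\,dt>0$ as $\Theta\to0$. Fix a small irrational $\Theta>0$. The potential then has nondegenerate critical points. By the Poincar\'e--Melnikov theorem \cite[\S4.8]{GH}, for small $\mu\ne0$ the stable and unstable manifolds of the periodic orbit $J=0$ intersect transversally in its energy level. This persists for small $\ep$.

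The parity statements follow from the symmetry $\iota$. On $J=0$, $\arg\zeta_\pm$ has speed $-24\pm8\Theta$, whatever the value of $\mu$. Hence $\alpha_*=3\pi/\Theta-\pi$.
\end{proof}

The points $\xi_j$ depend smoothly on $\ep^2$. They tend to 0 exponentially as $|j|\to\infty$, and so do their derivatives in $\ep^2$. Let $p\in[A|\log\ep_0|,2A|\log\ep_0|]$ be an integer, where $A$ is so large that $|\xi_{\pm p}|\le\ep^R$. Let $\zeta^+$ be the trajectory of $Z^\ep$ starting from $(\theta,\xi)=(0,\xi_{-p})$, and let $\zeta^-=\iota\zeta^+$. Denote by $\ep^2\tau$ the time taken by its first $2p$ returns, and set
\[
\tilde\alpha=\sum_{j=-p}^{p-1}\alpha(\xi_j),\qquad\theta_*=\nu\tau+\tilde\alpha.
\]
We call $[l\tau,(l+1)\tau]$ the $l$-th block. The next lemma says that a sign can be prescribed freely on each block.

\begin{lemma}\label{shadow}
Assume \eqref{H}. For every sequence of signs $(\sigma_l)_{l\ge0}$ there is $z_0$ such that, for $0\le t<\tau$ and $l\tau+t\le\ep^{-r}$,
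\begin{equation}\label{model}
z(l\tau+t)=\ep\,e^{-\im l\theta_*-\im\nu t}\,\zeta^{\sigma_l}(\ep^2t)+O(\ep^K).
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta=\ep^{R-r-3}$. Take $z_0/\ep$ on $\Sigma$, with $\theta=0$, in the energy level of lemma \ref{homo}. Along the solution, $|\zeta|$ and $Z^\ep$ vary by $O(\delta)$. As long as they remain in the domain of $\mathcal F$, the successive returns satisfy $\xi^{(j+1)}=\mathcal F(\xi^{(j)})+O(\delta)$. They depend continuously on $z_0$, because $\zeta$ crosses $\Sigma$ transversally.

Let $(\hat\xi_j)$ be the concatenation of the words $\sigma_l(\xi_{-p},\dots,\xi_{p-1})$. It also satisfies $\hat\xi_{j+1}=\mathcal F(\hat\xi_j)+O(\delta)$. The compact invariant set formed by 0 and the $\pm\xi_j$ is hyperbolic. So there are affine coordinates $(a,b)$ centered at the $\hat\xi_j$, uniformly equivalent to the Euclidean ones, in which $\mathcal F$ reads
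\[
(a,b)\mapsto(\ell_ja,\ell_j'b)+o(|a|+|b|)+O(\delta),\qquad|\ell_j|\ge1+c,\quad|\ell_j'|\le1-c.
\]

Consider the squares $|a|,|b|\le C'\delta$, with $C'$ a large constant. Suppose that $\xi^{(j)}$ crosses the $j$-th square from one side $a=\pm C'\delta$ to the other as $z_0$ runs over an arc. Then $\xi^{(j+1)}$ crosses the next square in the same way on a subarc. Starting from the segment $b=0$ of the first square, we get by induction a $z_0$ with $\xi^{(j)}=\hat\xi_j+O(\delta)$ for all the returns considered. The accumulated errors on the return times of $\zeta$ and on $\theta$ are $O(\ep^{-r}\delta)=O(\ep^K)$.
\end{proof}

\subsection{Proof of theorem \ref{thm2}}

In this subsection the exponents $C$ are absolute. In particular they do not depend on $K$, although the constants in $O(\cdot)$ may. Let $\mathcal X$ be the set of sums of at most four terms $\pm\omega$, where $\omega\le N^3$ is an eigenvalue of $\Lambda$ on $\mathcal S$.

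\begin{lemma}\label{gen}
One can choose $p$ and $\ep$ so that
\[
\dist(\tau\mathrm x-\ell\theta_*,2\pi\Z)\ge\ep^C
\]
for all $\mathrm x\in\mathcal X$ and all integers $|\ell|\le K^2$, unless $\ell=0$ and the terms of $\mathrm x$ cancel in pairs.
\end{lemma}

\begin{proof}
The phase to be estimated is $(\mathrm x-\ell\nu)\tau-\ell\tilde\alpha$. The number $\ep^2\tau$ is comparable to $p$. The derivatives of $\ep^2\tau$ and $\tilde\alpha$ in $\ep$ are $O(p\ep)$. Also $\tilde\alpha=2p\alpha_*+\alpha'+o(1)$ for some constant $\alpha'$. Since $\alpha_*/\pi$ is irrational, we can choose $p$ so that $\ell\tilde\alpha$ stays at a fixed distance from $2\pi\Z$ for $1\le|\ell|\le K^2$.

Assume first that $|\mathrm x-\ell\nu|<\ep_0^3$, so that $(\mathrm x-\ell\nu)\tau=o(1)$. If $\ell\ne0$ we are done. Let $\ell=0$. By Liouville's inequality in $\mathbb Q(\sqrt2,\sqrt3)$, the distinct eigenvalues \eqref{spec} involved are separated by $N^{-C}$. Apply lemma \ref{div} i), with $c$ just below the largest eigenvalue that does not cancel. It gives $|\mathrm x|\ge\ep^C$, which suffices.

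Assume now that $|\mathrm x-\ell\nu|\ge\ep_0^3$. On $[\ep_0,2\ep_0]$, the derivative of the phase has constant sign and is comparable to $p|\mathrm x-\ell\nu|\ep_0^{-3}\ge1$. So the phase is within $\delta$ of $2\pi\Z$ only on a set of measure $O(\delta)$. There are $O(\ep_0^{-C})$ such phases, and we take for $\delta$ a large enough power of $\ep_0$.
\end{proof}

\begin{lemma}\label{herm}
Let $\varsigma=k\sqrt\pi$ and $c>0$. If $n$ is large, $j-n$ is even and $c\le(j-n)/(\varsigma\sqrt n)\le1$, then
\[
\max_\pm|\langle\sin(ky)h_n,h_{j\pm1}\rangle|\ge c'n^{-1/4},
\]
with $c'>0$ independent of $n$ and $j$.
\end{lemma}

\begin{proof}
We have $ky=\varsigma(\mathsf a+\mathsf a^*)$, where $\mathsf a$ is the annihilation operator. Hence $e^{\im ky}h_n$ is an eigenfunction of $(\mathsf a^*+\im\varsigma)(\mathsf a-\im\varsigma)$ with eigenvalue $n$. Writing it as $\sum_j\im^{j-n}R_jh_j$, we get
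\begin{gather*}
\varsigma\big(\sqrt{j+1}\,R_{j+1}+\sqrt j\,R_{j-1}\big)=(j-n+\varsigma^2)R_j,\\
\sum_j(j-n)^2|R_j|^2=\varsigma^2(2n+1)+\varsigma^4.
\end{gather*}
Put $t_j=(j-n)/(\varsigma\sqrt n)$. By Chebyshev's inequality, the range $|t_j|\le3/2$ carries at least one tenth of $\sum|R_j|^2=1$. In this range
\[
R_{j+1}+R_{j-1}=t_jR_j+O(n^{-1/2})(|R_j|+|R_{j-1}|).
\]
So the uniformly positive definite form $|R_j|^2+|R_{j-1}|^2-t_j\Re(R_j\bar R_{j-1})$ changes by a factor $1+O(n^{-1/2})$ at each of the $O(\sqrt n)$ steps. It is therefore comparable to $n^{-1/2}$ throughout the range.

If $t_j\ge c$, the recurrence bounds $|R_j|$ by a constant times $|R_{j+1}|+|R_{j-1}|$. Finally, by parity, $|R_{j\pm1}|=|\langle\sin(ky)h_n,h_{j\pm1}\rangle|$.
\end{proof}

We assume \eqref{H} and derive a contradiction in four steps.

\medskip\noindent\emph{Step 1: the equation in $\mathcal S$.}
The solution is invariant under the rotation of angle $2\pi/N$. Let $\bar v$ be its average over all rotations, and $w=v-\bar v$. Then $w$ contains only angular momenta of modulus at least $N$.

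Choose an orthonormal eigenbasis of $\mathcal S$ containing the $\phi_n$. To each basis vector $\phi$, of frequency $\omega$, attach two indices $\gamma=(\phi,\pm)$, with $\omega_\gamma=\pm\omega$ and
\[
c_{(\phi,+)}=e^{\im\omega t}\langle u,\phi\rangle,\qquad c_{(\phi,-)}=e^{-\im\omega t}\langle\bar u,\phi\rangle.
\]
By \eqref{H}, $\|c\|_{\ell^2}$ and $\|w\|_{L^2}$ are $O(\mathfrak m)$, where $\mathfrak m=N^{1/2+\varkappa-s}$. For large $s$ we also have $\|w\|_{L^\infty}\le\ep^{2K}$.

Write $f'(v)=f'(\bar v)+f''(\bar v)w+O(w^2)$. The first term is orthogonal to $\mathcal S$. Let $\mathcal G$ be the set of indices with $j_1\le N+C_K$, where $C_K$ is a large constant. On spherical harmonics of angular momentum $N$, multiplication by $x_3$ couples the degrees $j_1$ and $j_1+1$ with the coefficient
\[
\Big(\frac{(j_1+1)^2-N^2}{4(j_1+1)^2-1}\Big)^{1/2}.
\]
This is $O(N^{-1/2})$ when $j_1-N$ is bounded. So $x_3^{4K}$ has norm $O(N^{-2K})$ on the modes of $\mathcal G$, and the quartic term of \eqref{f} is negligible there.

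Given signs $(\sigma_l)$, take the solution provided by lemma \ref{shadow}. Let $\hat z(t)$ be the main term in \eqref{model}, and set
\[
q(t)=K(K-1)\,x_3'\sin(ky_2)\,v^\flat(\hat z(t))^{K-2}=O(\ep^{K-2}).
\]
Multiplication by $q$ preserves $\mathcal S$. Using lemma \ref{nf} iv), we obtain in $\ell^2(\mathcal G)$
\begin{equation}\label{ode}
\begin{gathered}
\dot c_\gamma=\sum_{\gamma'}\mathcal K_{\gamma\gamma'}(t)c_{\gamma'}+O(\ep^{2K-4}\mathfrak m),\\
\mathcal K_{\gamma\gamma'}=-\im\operatorname{sgn}(\omega_\gamma)\,\frac{e^{\im(\omega_\gamma-\omega_{\gamma'})t}}{2|\omega_\gamma\omega_{\gamma'}|^{1/2}}\,\langle q\phi_{\gamma'},\phi_\gamma\rangle.
\end{gathered}
\end{equation}
The polynomial $v^\flat$ is odd, so $q$ contains only odd harmonics $\ell$ of the phase of $\hat z$, with $|\ell|<K^2$. The integral of $\mathcal K_{\gamma\gamma'}$ over the $l$-th block therefore has the form
\begin{equation}\label{kick}
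\sum_{\ell\text{ odd}}e^{\im l(\tau(\omega_\gamma-\omega_{\gamma'})-\ell\theta_*)}\big(k^0_{\gamma\gamma'\ell}+\sigma_lk^1_{\gamma\gamma'\ell}\big).
\end{equation}
The coefficients depend neither on $l$ nor on the signs. For fixed $\gamma$ they are $O(\kappa)$ in $\ell^2_{\gamma'}$, where $\kappa=\tau\ep^{K-2}\le\ep^{K-5}$.

\medskip\noindent\emph{Step 2: an upward transition is always available.}
We show that for each $a=(\phi_n,+)$ with $N^2\le n\le N^4$ there is $b=(\phi_{n'},+)$ such that
\begin{equation}\label{up}
\omega_b-\omega_a=\nu+O(\ep^2),\qquad|k^1_{ba1}|\ge\ep^C\kappa.
\end{equation}
The integral of $x_3'v^\flat(z)^{K-2}$ over $S_2$ is odd under $\iota$. It follows that $|k^1_{ba1}|$ is a positive constant times
\[
\frac{\ep^{K-2}\,|\langle\sin(ky)h_n,h_{n'}\rangle|}{(\omega_a\omega_b)^{1/2}}\,\Big|\int_0^\tau e^{\im(\omega_b-\omega_a-\nu)t}g_\ep(\zeta^+(\ep^2t))\,dt\Big|,
\]
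where $g_\ep(\zeta)=g(\zeta)+O(\ep^2|\zeta_3|)$ and
\[
g(\zeta)=\int_0^{2\pi}e^{\im\vartheta}\,|\Re(e^{-\im\vartheta}\zeta)|^{K-3}\,\Re(e^{-\im\vartheta}\zeta_3)\,d\vartheta.
\]
Here we used that $\int_{S_2}x'(U\cdot x')^{K-2}dx'$ is a positive multiple of $|U|^{K-3}U$.

We have $g=O(|\zeta_3|)$, and $\Re(\bar\zeta_3g)>0$ when $\zeta_3\ne0$. So the restriction of $g$ to the homoclinic trajectory of $Z^0$ is integrable and not identically zero. Its Fourier transform is bounded away from zero on some compact interval $\mathcal J$. Up to a time translation and a constant phase, $\zeta^+$ converges to that trajectory as $\ep\to0$, with uniform exponential decay of $\zeta_3$. Thus the time integral has modulus at least $c\ep^{-2}$ whenever $\omega_b-\omega_a-\nu\in\ep^2\mathcal J$.

Consecutive frequencies of the $\phi_{n'}$ differ by $O(1/N)=O(\ep^3)$, so this window contains many consecutive values of $n'$. Since $\sqrt3\,n\le\omega_a^2\le3n$, these values satisfy $\nu\sqrt n\le n'-n\le3\nu\sqrt n\le\varsigma\sqrt n$. Lemma \ref{herm} now gives \eqref{up}.

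\medskip\noindent\emph{Step 3: choice of the signs.}
Fix such a pair $a,b$, and put $\varphi_*=\tau(\omega_b-\omega_a)-\theta_*$. On $B$ consecutive blocks, draw independent signs with means $\cos(l\varphi_*+\varphi_0)$. We examine the rows $a$ and $b$ of the integral of $\mathcal K$ over these blocks. They involve only columns in $\mathcal G$. Since $q$ is smooth and $\omega_a,\omega_b=O(N^2)$, the columns with $|\omega_{\gamma'}|>N^3$ contribute $O(\ep^\infty)$.

By \eqref{kick}, the expectation of these rows is a sum of geometric series. Their phases are
\[
\tau(\omega_\gamma-\omega_{\gamma'})-\ell\theta_*+e\varphi_*,\qquad\gamma\in\{a,b\},\quad\ell\text{ odd},\quad e\in\{0,\pm1\}.
\]
The exception in lemma \ref{gen} requires $\ell=-e$. As the eigenvalues of $a$ and $b$ are simple in $\mathcal S$, it occurs only for $(\gamma,\gamma',\ell)=(b,a,1)$ and $(a,b,-1)$. All the other series add up to $O(\ep^{-C}\kappa)$ in $\ell^2_{\gamma'}$.

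The first exceptional term equals $\frac B2e^{-\im\varphi_0}k^1_{ba1}$. We choose $\varphi_0$ so that it is a positive number $\vartheta$. Then $\vartheta\ge\ep^CB\kappa$ and $\vartheta=O(B\kappa)$. Because $\mathcal K_{ab}=-\overline{\mathcal K_{ba}}$, the second exceptional term equals $-\vartheta$.

The variance of the two rows is $O(B\kappa^2)$. So for some choice of the signs they are within $O(B^{1/2}\kappa)$ of their expectation. This choice does not depend on the solution.

By \eqref{ode}, $c$ varies by $O(B\kappa\mathfrak m)$ in $\ell^2(\mathcal G)$ during the $B$ blocks. Integrating \eqref{ode}, we find that these blocks rotate the pair $(c_a,c_b)$ by the angle $\vartheta$, up to an error
\[
O\big(\kappa(\ep^{-C}+B^{1/2}+B^2\kappa)\,\mathfrak m\big).
\]
Repeat the construction $\lceil\pi/2\vartheta\rceil$ times. This takes a time $O(\ep^{-K-C})$. At the end, $c_b$ equals the initial value of $c_a$ up to
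\[
O\big(\ep^{-C}(B^{-1/2}+B\kappa)\,\mathfrak m\big).
\]
We take for $B$ a large power of $\ep^{-1}$, rounded to an integer, and then choose $K$ large. Both exponents depend only on $\varkappa$, and the last error becomes $O(\ep^{8+3\varkappa}\mathfrak m)$.

\medskip\noindent\emph{Step 4: conclusion.}
Start from $a=(\phi_{N^2},+)$, for which $c_a(0)=\ep N^{1/2-s}$ by \eqref{data}. Apply steps 2 and 3 repeatedly, until an index $b$ with $\omega_b\ge N^2$ is reached. By \eqref{up} this requires $O(N^2)$ transitions. The total time is therefore at most $\ep^{-r}$, with $r=K+C$ depending only on $\varkappa$.

This defines the sequence of signs, and lemma \ref{shadow} provides a solution which follows it. At the final time,
\[
|c_b|\ge\ep N^{1/2-s}-O(N^2\ep^{8+3\varkappa}\mathfrak m)\ge\tfrac12\ep N^{1/2-s}.
\]
On the other hand, \eqref{H} gives $|c_b|=O(\omega_b^{1/2+\varkappa-s})=O(N^{1+2\varkappa-2s})$. For large $s$ and small $\ep_0$ these two bounds are incompatible. Hence \eqref{H} fails, which proves the theorem. \qed

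\end{document}
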